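# Algebraicity of Darmon's ATR points on curves isogenous to their conjugate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Darmon constructed complex points on elliptic curves over real quadratic fields by integrating Hilbert modular forms over chains bounded by closed geodesics. He conjectured that these "ATR points" are algebraic. We prove this for genus characters, under a sign condition, for curves isogenous over the base field to their Galois conjugate. We also prove the predicted criterion for the point to have infinite order. The sign condition is automatic for curves with everywhere good reduction.

## 1. Introduction

### 1.1. ATR points

Fix $\overline{\mathbb Q}\subset\mathbb C$, and write $\hat A=A\otimes\hat{\mathbb Z}$. Let $F\subset\mathbb R$ be a real quadratic field, with real places $\infty_1$ (the inclusion) and $\infty_2$, automorphism $\sigma$, and quadratic character $\chi_F$. Let $M/F$ be an *almost totally real* (ATR) quadratic extension: it is complex at $\infty_1$ and split at $\infty_2$. Let $E/F$ be an elliptic curve of conductor $\mathfrak n$, and let $\pi$ be its automorphic representation [FLS]. Assume the Heegner hypothesis:

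**(H)** Every prime dividing $\mathfrak n$ splits in $M$.

A *genus character* is a Hecke character $\chi$ of $M$ with $\chi^2=1$ that is trivial on $\mathbb A_F^\times$ and at infinity. Then
$$\operatorname{Ind}_M^F\chi=\chi_1\oplus\chi_2,\qquad \chi=\chi_i\circ N_{M/F},\qquad \chi_i^2=1 .$$
We number these so that $\chi_2$ is totally even and $\chi_1$ is odd exactly at $\infty_1$. Let $F_1/F$ be the field cut out by $\chi_1$. If $\chi=1$, then $\chi_2=1$ and $F_1=M$.

Let $\mathbb D=(\mathbb C\smallsetminus\mathbb R)^2$, and let $\iota_j$ be conjugation of the $j$-th coordinate. For small compact open $U$ put
$$X_F=\mathrm{PGL}_2(F)\backslash\mathbb D\times\mathrm{PGL}_2(\hat F)/U .$$
Embed $M$ in $M_2(F)$. In suitable coordinates, the torus $T_M=M^\times/F^\times$ preserves
$$\widetilde C=\{i\}\times\{iy:y\in\mathbb R^\times\},$$
which we orient by increasing $|y|$. All Haar measures on finite adelic tori will give rational volume to compact open subgroups. Put $U_T=U\cap T_M(\hat F)$. The ATR cycle is
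$$C_\chi=\operatorname{vol}(U_T)\,\big[T_M(F)\backslash\widetilde C\times T_M(\hat F)/U_T\big],\tag{1}$$
with the component through $(z,t)$ weighted by $\chi(t)$. These cycles are compatible under change of level.

Irreducible lattices in $\mathrm{PSL}_2(\mathbb R)^2$ have finite abelianization. Hence $C_\chi=\partial\Sigma$ for a compact rational 2-chain $\Sigma$. Represent cuspidal cohomology classes by harmonic cusp forms, and set
$$\mathrm{AJ}(h)=\int_\Sigma h\in\mathbb R/\mathbb Q,\qquad h\in H^2_{\rm cusp}(X_F,\mathbb Q).$$
This is independent of $\Sigma$ and of $U$. It is $\iota_2$-invariant and transforms by $\chi$ under $T_M(\hat F)$.

Let $\pi_{\mathbb Q}$ be the rational model of the finite part of $\pi$. In the limit over $U$, the $\pi$-part of $H^2_{\rm cusp}$ consists of four copies of $\pi_{\mathbb Q}$, one for each pair of eigenvalues of $(\iota_1,\iota_2)$. Fix isomorphisms $\phi\mapsto h^\pm_\phi$ onto the copies with eigenvalues $(\pm1,+1)$. Choose nonzero periods $\lambda^+\in\mathbb R$ and $\lambda^-\in i\mathbb R$ of $E$ at $\infty_1$, and define
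$$P_\chi(\phi)=\mathrm{AJ}(h_\phi^+)\lambda^++\mathrm{AJ}(h^-_\phi)\lambda^-\ \in\ \mathbb C/(\mathbb Q\lambda^++\mathbb Q\lambda^-)=E(\mathbb C)\otimes\mathbb Q .$$

To compare with Darmon's definition, let $\omega_\phi$ be the holomorphic 2-form of $\phi$. Darmon integrates
$$\omega_\phi+\iota_2^*\omega_\phi=\Omega^+h_\phi^++\Omega^-h_\phi^-$$
over $\Sigma$. He passes to $E(\mathbb C)$ using Oda's period conjecture, which provides a homothety taking $\mathbb Q\Omega^\pm$ to $\mathbb Q\lambda^\pm$. The result is $P_\chi(\phi)$ for one choice of $\lambda^\pm$. Our theorem holds for every choice, so its proof does not use Oda's conjecture.

In particular, suppose an $\mathcal O_F$-order $\mathcal O\subset M$ of conductor prime to $\mathfrak n$ is optimally embedded in an Eichler order of level $\mathfrak n$. Let $\phi$ be the corresponding newvector, and let $\chi$ factor through $\operatorname{Pic}\mathcal O$. Then $P_\chi(\phi)$ is a nonzero rational multiple of $\sum_{\mathfrak a\in\operatorname{Pic}\mathcal O}\chi(\mathfrak a)P_{\mathfrak a}$, where the $P_{\mathfrak a}$ are the ATR points of $\mathcal O$.

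### 1.2. Previous results

Darmon [Da, Ch. 8] conjectured that the $P_{\mathfrak a}$ are defined over the ring class field of $\mathcal O$. He also conjectured that their trace lies in $E(M)$ and, for the maximal order, has infinite order exactly when $L'(E/M,1)\ne0$. See [GM, §2] for this formulation and [Gä] for an adelic one.

Darmon–Logan [DL] and Guitart–Masdeu [GM] gave numerical evidence. For Shimura's $\mathbb Q$-curves, Darmon–Rotger–Zhao [DRZ] built points of $E(M)$ from classical Heegner points and conjectured a relation with the ATR points.

For Darmon's *$p$-adic* points, rationality for genus characters was proved by Bertolini–Darmon [BD], under a sign condition, and extended in [LV], [LMH] and elsewhere. Those proofs use Hida families and $p$-adic $L$-functions, and do not apply to the archimedean construction. To my knowledge, no ATR point of infinite order has previously been proved algebraic.

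### 1.3. New results

Write $w(E,\chi_i)$ for the root number of the twist of $E/F$ by $\chi_i$.

**Theorem.** *Assume (H), that $E$ is isogenous over $F$ to $E^\sigma$, and that $w(E,\chi_2)=+1$.*

**(a)** *For every $\phi\in\pi_{\mathbb Q}$, the point $P_\chi(\phi)$ lies in $(E(F_1)\otimes\mathbb Q)^{\chi_1}$.*

**(b)** *We have $P_\chi(\phi)\ne0$ for some $\phi$ if and only if $L'(E/M,\chi,1)\ne0$. If the conductor $\mathfrak c$ of $\chi$ is prime to $\mathfrak n$, one may take the newvector attached to the order of conductor $\mathfrak c$.*

The isogeny hypothesis holds for every curve defined over $\mathbb Q$. A point of $E(\mathbb C)$ with an algebraic multiple is algebraic, so (a) gives algebraicity in the usual sense.

**Corollary.** *Let $E/F$ have everywhere good reduction and be $F$-isogenous to $E^\sigma$. Let $M$ be any ATR extension.*

1. *For every order, the trace of the ATR points lies in $E(M)\otimes\mathbb Q$. For the maximal order, it is nonzero if and only if $L'(E/M,1)\neq0$.*
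2. *If $\operatorname{Pic}\mathcal O$ is killed by 2, then every individual $P_{\mathfrak a}$ lies in $E(H_{\mathcal O})\otimes\mathbb Q$, where $H_{\mathcal O}$ is the ring class field. In that group, $\operatorname{rec}(\mathfrak b)P_{\mathfrak a}=P_{\mathfrak{ab}}$.*

This covers the three curves studied in [DL]. We do not control denominators, and we do not compute the exact constant predicted in [DRZ]. Characters of higher order, curves not isogenous to their conjugate, and the case $w(E,\chi_2)=-1$ are not settled here.

### 1.4. Method

Schwagenscheidt [Sch] showed that the cycle integral of the derivative of a Siegel theta function is expressed by a Hecke theta series. He then obtained rationality results from Stokes' theorem. We apply this idea in signature $(2,2)$, where the cycle integral is governed by a Hecke theta series over an *imaginary* quadratic field $K$.

For a genus character, this theta series also comes from a second quadratic extension of $K$, as in Hecke's identities between definite and indefinite theta series. The second extension produces the cycle (Heegner divisor) × (geodesic) on a product of Shimura curves. We integrate the Kudla–Millson theta series over chains bounded by the two cycles; such incomplete theta integrals were studied in [FK]. The two integrals differ by a modular form with rational coefficients. This identifies the ATR point with a combination of Heegner points.

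## 2. Cycles attached to binary forms over $K$

Let $K\subset\mathbb C$ be imaginary quadratic. Let $L$ be a quadratic étale $K$-algebra with norm $N=N_{L/K}$, let $\xi$ be a finite order Hecke character of $L$, and let $\alpha\in K^\times$. Put
$$V=L,\qquad Q(x)=\operatorname{tr}_{K/\mathbb Q}(\alpha Nx).$$
This space has signature $(2,2)$. Let $G=\mathrm{GSO}(V)$, with similitude character $\mu$. It has the maximal torus $T=\{t\in L^\times:Nt\in\mathbb G_m\}$.

**The reflex algebra.** Regard the four embeddings of $L$ as the edges of a square, with opposite edges agreeing on $K$. The Galois sets of vertices and of diagonals define étale algebras $M_L\supset F_L$ of degrees 4 and 2. The usual description of quaternary similitude groups gives
$$G=(B^\times\times\mathbb G_m)/F_L^\times,\qquad T=(M_L^\times\times\mathbb G_m)/F_L^\times .\tag{2}$$
Here $B\supset M_L$ is a totally indefinite quaternion algebra over $F_L$, and $z\in F_L^\times$ is embedded as $(z,N_{F_L/\mathbb Q}z^{-1})$. The element $(m,c)$ of $T$ is $c\rho(m)\in L^\times$, where the value of $\rho(m)$ on an edge is the product of the values of $m$ at its endpoints. By Hilbert 90, (2) also holds on rational and adelic points.

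The group $K^\times/\mathbb Q^\times NL^\times=H^1(\mathbb Q,T)$ embeds in $H^1(\mathbb Q,T/\mathbb G_m)\subset\operatorname{Br}(F_L)$. It therefore satisfies the Hasse principle. There is no condition at infinity, so
$$K^\times\cap\hat{\mathbb Q}^\times N\hat L^\times=\mathbb Q^\times NL^\times .\tag{3}$$

**Real coordinates.** For $x\in M_2(\mathbb R)$ write
$$\ell_x(z_1,z_2)=(z_1,1)\,x\,(z_2,1)^t=\mathbf az_2+\mathbf b,\qquad \mathbf a=x_{11}z_1+x_{21},\quad \mathbf b=x_{12}z_1+x_{22}.$$
All nondegenerate binary forms over $\mathbb C$ are isomorphic. We may thus identify $V_{\mathbb R}$ with $M_2(\mathbb R)$ so that
$$\alpha Nx=\mathbf a\overline{\mathbf b}/2i\quad\text{at }z_1=i.\tag{4}$$
Then $Q=\det$. The group $G(\mathbb R)$ acts on $\mathbb D$, and $T(\mathbb R)$ preserves $\widetilde C$ with its orientation.

Formula (1), with $(T,\xi)$ in place of $(T_M,\chi)$, defines a cycle $C$ on
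$$X=G(\mathbb Q)\backslash\mathbb D\times G(\hat{\mathbb Q})/U .$$
Coefficients in $\overline{\mathbb Q}$ are always treated formally, by extension of scalars from $\mathbb Q$. Thus integrals take values in $\mathbb C\otimes_{\mathbb Q}\overline{\mathbb Q}$. Put $\mathbb T=(\mathbb R/\mathbb Q)\otimes_{\mathbb Q}\overline{\mathbb Q}$.

We choose a chain $\Sigma$ with $\partial\Sigma=C$ as follows.

**Field case: $F_L$ is a field.** Take any compact $\Sigma$. As in §1.1, we obtain a functional $\mathrm{AJ}:H^2_{\rm cusp}(X,\overline{\mathbb Q})\to\mathbb T$. It is $\iota_2$-invariant and transforms by $\xi^{-1}$ under $T(\hat{\mathbb Q})$.

**Product case: $F_L=\mathbb Q\times\mathbb Q$.** Then $M_L=K_1\times F_2$ and $L=K_1\otimes F_2$. Here $K_1$ is imaginary quadratic, and $F_2$ is real quadratic or $\mathbb Q\times\mathbb Q$.

The space $V$ is similar to the norm form of an indefinite quaternion algebra $B_0/\mathbb Q$ containing $K_1$ and $F_2$. The element $t_1\otimes t_2$ acts by $x\mapsto t_1xt_2$. Conversely, every such $B_0$ arises from some $\alpha$: it is free of rank one over $L$, and the adjoint involution of $L$ has fixed algebra $K$.

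Let $B_0^\times\times B_0^\times$ act by $g_1xg_2^{-1}$. We replace $X$ by a finite cover $Y\times Y$, where $Y$ is a Shimura curve for $B_0$. Put
$$\psi_1=\xi|_{\mathbb A_{K_1}^\times},\qquad \psi_2=\xi|_{\mathbb A_{F_2}^\times}.$$
Let $D$ be the $\psi_1$-weighted CM divisor on $Y$, and let $\gamma$ be the $\psi_2^{-1}$-weighted sum of geodesics attached to $F_2$. After scaling $D$ by a positive rational number, $D\times\gamma$ maps to $C$. If $F_2$ is split, the geodesics join cusps.

We assume in this case that $\psi_1$ does not factor through $N_{K_1/\mathbb Q}$. Then $D$ has degree zero on every component of $Y$. Write $D=\partial b$ with $b$ compact, and take $\Sigma=b\times\gamma$.

## 3. Theta series and their cycle integrals

### 3.1. The theta kernel

Let $\tau$ lie in the upper half plane, with $v=\operatorname{Im}\tau$ and $q=e^{2\pi i\tau}$. Write $y_j=\operatorname{Im}z_j$. For $(x,u)\in V_{\mathbb R}\times\mathbb R^\times$, work on the components of $\mathbb D$ where $uy_1y_2>0$, and put
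$$\ell=\ell_x(z_1,z_2),\quad \ell^*=\ell_x(z_1,\bar z_2),\quad R=\frac{u|\ell|^2}{4y_1y_2},\quad R^*=\frac{u|\ell^*|^2}{4y_1y_2}.$$
Then $R^*-R=uQ(x)$. Kudla's Green function [Ku] is
$$\mathcal G(x,u)=\int_1^\infty e^{-4\pi vRt}\,\frac{dt}t .$$
For $x\neq0$, the function $\mathcal G+\log|\ell|^2$ is smooth.

Normalize $dd^c=\frac i{2\pi}\partial\bar\partial$. Put $\delta_j=dz_j/y_j$ and $\eta=\overline{\ell^*}\delta_1+\ell^*\delta_2$. Then $\partial\log R=i\eta/2\ell$. Away from the curve $D_x=\{\ell=0\}$, it follows that $dd^c\mathcal G$ equals the smooth Kudla–Millson form
$$\Psi(x,u)=\frac i{8\pi}e^{-4\pi vR}\Big(\frac{\pi vu}{y_1y_2}\,\eta\wedge\bar\eta-\delta_1\wedge\bar\delta_1-\delta_2\wedge\bar\delta_2\Big).\tag{5}$$
We use (5) also for $x=0$. On the other components of $\mathbb D$, set $\mathcal G=\Psi=0$. These objects are invariant under the simultaneous action of $G(\mathbb R)$, with $g(x,u)=(gx,\mu(g)^{-1}u)$. The form $\Psi$ is odd under $\iota_1\iota_2$.

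Let $\Phi$ be a $\overline{\mathbb Q}$-valued, locally constant, compactly supported function on $\hat V\times\hat{\mathbb Q}^\times$. Define a 2-form on $X$ by
$$\theta(\tau,\Phi)(z,g)=\sum_{(x,u)\in V\times\mathbb Q^\times}\Phi(g^{-1}x,\mu(g)u)\,\Psi(x,u)\,q^{uQ(x)} .$$
For each $g$, only finitely many $u$ occur. So $\theta$ transforms with weight 2 under some $\Gamma(n)$ [KM].

Let $Z_m(\Phi)$ be the sum of the curves $D_x$ with $uQ(x)=m$, with the same weights. Let $h(\Phi)$ be the coefficient of $q^1$ in the Petersson projection of $\theta$ to holomorphic cusp forms.

**Proposition 1.** *The form $h(\Phi)$ is a harmonic cusp form of type $(1,1)$. It represents the cuspidal part of the class of $Z_1(\Phi)$. In particular, its class is rational when $\Phi$ is rational.*

In the product case, the cuspidal part means the component in $H^1(\overline Y)\otimes H^1(\overline Y)$, where $\overline Y$ is the compactified curve.

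*Proof.* This is standard, and we recall the argument. Put $\mathbf g=\exp(2\pi i(R^*\tau-R\bar\tau))$. The coefficient of $\delta_j\wedge\bar\delta_j$ in $\Psi q^{uQ(x)}$ is a constant times
$$(1-4\pi vR^*)\mathbf g=2i\partial_\tau(v\mathbf g).$$
The sum of the terms $v\mathbf g$ is the weight 0 Siegel theta function. By Stokes' theorem, its $\tau$-derivative is orthogonal to holomorphic cusp forms.

The coefficient of $dz_1\wedge d\bar z_2$ is a constant times $k=v(\overline{\ell^*}/y_1y_2)^2\mathbf g$. Direct differentiation gives
$$\partial_{\bar z_1}k=\frac{\overline{\ell^*}\ell}{y_1^3y_2^2}\,\partial_\tau(v^2\mathbf g).$$
The sum of these terms is again the $\tau$-derivative of a weight 0 theta function. The same holds for $\partial_{z_2}k$. So the projection is holomorphic in $(z_1,\bar z_2)$.

This projection is the Doi–Naganuma or Shimizu lift of a cusp form. When $X$ has cusps, the Fourier expansion of the lift [Bo, Thm. 14.3] has no terms of norm zero, so the lift is cuspidal. The remaining coefficient of (5) is treated symmetrically.

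For a harmonic cusp form $\omega$, the theorem of Kudla–Millson [KM] gives
$$\int_X\theta\wedge\omega=\sum_{m>0}\Big(\int_{Z_m(\Phi)}\omega\Big)q^m .$$
There is no constant term because $\omega$ is orthogonal to invariant forms. This holds for every $\Phi$, hence at every cusp, so the series is a cusp form. Therefore $\int_X h(\Phi)\wedge\omega=\int_{Z_1(\Phi)}\omega$. ∎

### 3.2. The cycle integral

For $\nu\in\hat K^\times$, the set $\{(x,u)\in\hat L^\times\times\hat{\mathbb Q}^\times:u\alpha Nx=\nu\}$ is empty or a $T(\hat{\mathbb Q})$-torsor. Using the Haar measure of $T(\hat{\mathbb Q})$, define
$$W_\Phi(\nu)=\int_{u\alpha Nx=\nu}\Phi(x,u)\,\xi(x)^{-1}\ \in\overline{\mathbb Q}.$$
For $\nu\in\mathbb C\smallsetminus\mathbb R$ define
$$A(\nu,v)=\frac{\operatorname{Im}\nu}{4\pi}\int_{\mathbb R}\frac{\exp\big(-4\pi v(|\nu|\cosh t-\operatorname{Re}\nu)\big)}{|\nu|\cosh t-\operatorname{Re}\nu}\,dt .$$
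Put $A(\nu,v)=0$ for real $\nu$. Note that $A$ does not depend on $L$, $\xi$ or $\alpha$.

**Proposition 2.** *The integral $\int_\Sigma\theta(\tau,\Phi)$ converges absolutely, with a polynomial bound at every cusp. For $m\ne0$, its $m$-th Fourier term is*
$$\Big(n_m+\sum_{\nu\in K,\ \operatorname{tr}\nu=m}W_\Phi(\nu)A(\nu,v)\Big)q^m,\qquad n_m\in1\otimes\overline{\mathbb Q}.$$

*Proof.* **Convergence.** This is clear if $\Sigma$ is compact. Otherwise $F_2$ is split. Then $\Sigma$ consists of finitely many strips, on which $z_1$ lies in a compact segment and $z_2=iy$. The two columns of $x$ are rational subspaces of $V$, so $\mathbf a$ and $\mathbf b$ range over lattices in $\mathbb C$.

Only the off-diagonal terms of (5) survive on a strip, and
$$|\mathbf g|=\exp\big(-\pi v|u/y_1|\,(|\mathbf a|^2|y|+|\mathbf b|^2/|y|)\big).$$
Let $|y|\ge1$, let $v$ be bounded below, and use the measure $dy/y$. The terms with $\mathbf a\ne0$ have sum $O(e^{-c|y|})$ for some $c>0$. The terms with $\mathbf a=0$ give sums of the form
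$$s\sum_{\mathbf b}\varphi(\mathbf b)\,\mathbf b^2e^{-c's|\mathbf b|^2},\qquad s=v/|y|,$$
with $\varphi$ periodic, and the same sums with $\overline{\mathbf b}^2$.

These decay rapidly as $s\to\infty$. They also decay rapidly as $s\to0$, by Poisson summation, because $\mathbf b^2$ is harmonic. The integral over $|y|\ge1$ is therefore bounded in $\tau$. The range $|y|\le1$ is symmetric. Passing to another cusp in $\tau$ only changes $\Phi$.

**Stokes' theorem.** Write $\Sigma$ as a sum of cells $\Delta$ with geodesic edges, with no vertex on any of the countably many curves $D_x$ with $Q(x)\ne0$. In the field case we may choose $\Sigma$ in this way; another choice adds a closed chain, which changes only the rational intersection numbers $n_m$ [KM]. In the product case it suffices to subdivide $\gamma$ generically, because each $D_x$ is the graph of a Möbius transformation.

For a compact cell, apply Stokes' theorem to the smooth form $d^c(\mathcal G+\log|\ell|^2)$:
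$$\int_\Delta\Psi(x,u)=\int_{\partial\Delta}d^c\mathcal G(x,u)+\frac1{2\pi}\int_{\partial\Delta}d\arg\ell .\tag{6}$$
On each edge, $\ell$ is real analytic and not identically zero. At a zero, its argument jumps by a multiple of $\pi$. So the last term lies in $\frac12\mathbb Z$. It is independent of $v$, and it vanishes unless $D_x$ meets $\Delta$. For fixed $m=uQ(x)\neq0$, only finitely many terms of $\theta$ have this property.

For a strip, truncate in $|y|$ and pass to the limit. Since $Q(x)\neq0$, both $\mathbf a$ and $\mathbf b$ are nonzero. Hence the short sides contribute zero in the limit, and all sums converge absolutely. If $D_x$ meets the strip, then $|\mathbf a\mathbf b|$ is bounded in terms of $m$. So again only finitely many half-integers occur.

Now sum (6) over all cells and all $(x,u)$ with $uQ(x)=m$. The half-integers give $n_m$. The edges cancel, except along $C$.

**Unfolding.** The group $T(\mathbb Q)$ acts simply transitively on the rational pairs $(x,u)$ with a given value $\nu=u\alpha Nx\in K^\times$. We have $\operatorname{tr}\nu=m$. By (3), such a pair exists whenever an adelic one does. The integral along $C$ therefore unfolds to
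$$\sum_{\operatorname{tr}\nu=m}W_\Phi(\nu)\int_{\widetilde C}d^c\mathcal G(x,u).$$
On $\widetilde C$, put $|y|=|\mathbf b/\mathbf a|e^t$. Then (4) gives
$$R=|\nu|\cosh t-\operatorname{Re}\nu,\qquad \frac{\partial R}{\partial\operatorname{Re}z_2}=-\frac{\operatorname{Im}\nu}y .$$
Hence $d^c\mathcal G=\frac{\operatorname{Im}\nu}{4\pi}e^{-4\pi vR}R^{-1}dt$ there, and its integral is $A(\nu,v)$. ∎

### 3.3. Comparing different surfaces

**Proposition 3.** *Let $(L_j,\xi_j,\alpha_j,\Phi_j)$ be finitely many data as above, over the same field $K$. If $\sum_jW_{\Phi_j}=0$ on $K^\times$, then*
$$\sum_j\int_{\Sigma_j}h(\Phi_j)=0\quad\text{in }\mathbb T .$$

*Proof.* Expand $\sum_j\int_{\Sigma_j}\theta(\tau,\Phi_j)$ in a $\mathbb Q$-basis of $\overline{\mathbb Q}$, and let $\Xi(\tau)$ be one coordinate. It has weight 2 for some $\Gamma(n)$ and moderate growth. By Proposition 2,
$$\Xi=c(v)+\sum_{m\ne0}n_mq^m,\qquad n_m\in\mathbb Q .$$
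The function $v^2\partial_{\bar\tau}\Xi$ is $\Gamma(n)$-invariant and depends only on $v$. So it is constant, and
$$\Xi\in M_2(\Gamma(n))\oplus\mathbb CE_2^*,$$
where $E_2^*$ is the nonholomorphic Eisenstein series of weight 2.

This space has a basis of cusp forms and Eisenstein series whose nonconstant Fourier coefficients are rational. Its elements are determined by their nonconstant coefficients. Hence the cuspidal projection of $\Xi$ has rational coefficients.

By the bound in Proposition 2, this projection commutes with integration over $\Sigma_j$. Taking the coefficient of $q^1$ proves the claim. ∎

## 4. Two cycles with the same theta series

We now assume the hypotheses of the Theorem. Since $\pi\cong\pi^\sigma$, cyclic descent shows that $\pi$ is the base change of a weight 2 newform $f$ over $\mathbb Q$. Its nebentypus $\omega_f$ is $1$ or $\chi_F$. Put $\omega_0=\omega_f\chi_F$, which is also $1$ or $\chi_F$.

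Regard the embeddings of $M$ as the vertices of a square, with opposite vertices agreeing on $F$. Define $L$ by its edges and $K$ by its pairs of opposite edges. Complex conjugation is a reflection in a diagonal, so $K$ is imaginary quadratic. By construction, $M_L=M$ and $F_L=F$.

**Lemma 4.** *There is a finite order Hecke character $\xi$ of $L$ with $\xi(m,c)=\chi(m)\omega_0(c)$ on $T(\mathbb A)$. There is also a pair $(L',\xi')$ over $K$, belonging to the product case, such that*
$$\operatorname{Ind}_L^K\xi\cong\operatorname{Ind}_{L'}^K\xi' .$$
*Its characters $\psi_1,\psi_2$ satisfy*
$$\operatorname{Ind}_{K_1}^{\mathbb Q}\psi_1\cong\operatorname{Ind}_F^{\mathbb Q}\chi_1,\qquad \operatorname{Ind}_{F_2}^{\mathbb Q}\psi_2\cong\operatorname{Ind}_F^{\mathbb Q}\chi_2,\qquad \psi_i|_{\mathbb A^\times}=\omega_f .\tag{7}$$

*Proof.* The formula $\chi(m)\omega_0(c)$ defines a character of $T(\mathbb A)$ that is trivial on $T(\mathbb Q)T(\mathbb R)$. Choose a compact open $U_L\subset\hat L^\times$, consisting of elements congruent to 1 modulo 3, such that the character is trivial on $T(\hat{\mathbb Q})\cap U_L$.

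Suppose $lk\in T(\hat{\mathbb Q})$ with $l\in L^\times$ and $k\in U_L$. Then $Nl/\overline{Nl}$ is a unit of $K$ congruent to 1 modulo 3, so it equals 1. Thus $l\in T(\mathbb Q)$ and $k\in T(\hat{\mathbb Q})$. The character therefore extends to the finite group $\hat L^\times/L^\times U_L$. Let $\xi$ be such an extension.

Let $l\mapsto l^\dagger$ be the automorphism of $L/K$. For an idele $l$, let $m$ be the idele of $M$ whose value at a vertex is the product of the values of $l$ on the two adjacent edges. Inspection of the square gives
$$l/l^\dagger=\rho(m)\,N_{L/\mathbb Q}(l)^{-1},\qquad N_{M/F}m=N_{L/\mathbb Q}l .$$
Consequently
$$\xi/\xi^\dagger=\kappa\circ N_{L/\mathbb Q},\qquad \kappa=\omega_0\cdot\chi_1|_{\mathbb A^\times}.$$
The character $\kappa$ is odd and quadratic. Let $K_1$ be its imaginary quadratic field, and put $L'=K\otimes K_1$.

If $K_1\ne K$, then $\operatorname{Ind}\xi$ is invariant under twisting by the character of $L'/K$, so it is induced from $L'$. If $K_1=K$, then $\xi=\xi^\dagger$. In that case $\operatorname{Ind}\xi$ is a sum of two characters, so it is induced from $L'=K\times K$. This gives $\xi'$. The reflex algebra of $L'$ is $K_1\times F_2$, where $F_2$ corresponds to the even character $\kappa\chi_K$.

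Consider the tensor induction of $\operatorname{Ind}_L^K\xi$ from $K$ to $\mathbb Q$. It is a sum of four lines indexed by pairs of adjacent edges, that is, by vertices. Tensor induction of a character is composition with the transfer. So class field theory identifies this representation with $\operatorname{Ind}_{M_L}^{\mathbb Q}(\xi\circ\rho)$. Applying this to both $L$ and $L'$ gives
$$\operatorname{Ind}_F^{\mathbb Q}\chi_1\oplus\operatorname{Ind}_F^{\mathbb Q}\chi_2\cong\operatorname{Ind}_{K_1}^{\mathbb Q}\psi_1\oplus\operatorname{Ind}_{F_2}^{\mathbb Q}\psi_2 .$$

The first summand on the left is odd. It is irreducible, because $\chi_1$ and $\chi_1^\sigma$ have different signs. Complex conjugation acts trivially on $\operatorname{Ind}\psi_2$, because $\xi'$ is trivial at infinity. This proves the two isomorphisms in (7). It also shows that $\psi_1$ does not factor through the norm.

Taking determinants gives $\kappa\,\psi_1|_{\mathbb A^\times}=\chi_F\,\chi_1|_{\mathbb A^\times}$. Hence $\psi_1|_{\mathbb A^\times}=\omega_f$. Both $\psi_i$ restrict to $\xi'|_{\mathbb A^\times}$. ∎

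For $p$ split in $F$, let $\varpi$ be the idele equal to $p$ at $p$ and to 1 elsewhere. Define
$$(t_p\Phi)(x,u)=1_{\mathbb Z_p}(u_pQ(x_p))\,\Phi(x,\varpi u)+p\,\Phi(\varpi^{-1}x,\varpi u).$$
This operator commutes with $G(\hat{\mathbb Q})$. Since $\xi(\varpi)=\xi'(\varpi)=1$, for both $L$ and $L'$ we have
$$W_{t_p\Phi}(\nu)=1_{\mathbb Z_p}(\operatorname{tr}\nu_p)\,W_\Phi(\varpi\nu)+p\,W_\Phi(\varpi^{-1}\nu).\tag{8}$$

**Lemma 5.** *Given $(\alpha,\Phi)$ for one of the pairs $(L,\xi)$, $(L',\xi')$, there are finitely many $(\alpha_j,\Phi_j)$ for the other such that*
$$W_{e\Phi}=\sum_jW_{e\Phi_j}\quad\text{on }K^\times$$
*for every polynomial $e$ in the operators $t_p$.*

*Proof.* The argument is symmetric, so start with $L$. At a finite place $w$ of $K$, consider the functions
$$k_{\beta,\varphi}(\nu)=\int_{\beta Nx=\nu}\varphi(x)\xi_w(x)^{-1},\qquad \beta\in K_w^\times,\quad \varphi\in C_c^\infty(L_w).$$
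The measure is that of the norm-one group.

By the Weil representation construction [JL, §§1, 3, 4], their span $\mathcal K_w$ is $|\cdot|^{-1/2}$ times the Kirillov model of the representation with parameter $\operatorname{Ind}\xi_w^{-1}$. For unramified data, $k_{1,1_{\mathcal O}}$ is the normalized spherical vector. By Lemma 4, these spaces and spherical vectors are the same for $L$ and $L'$. The generators are $\overline{\mathbb Q}$-valued, so the equality holds over $\overline{\mathbb Q}$.

Put $\mathcal K_p=\bigotimes_{w\mid p}\mathcal K_w$. For a pure tensor $\Phi$, the local factor of $W_\Phi$ is
$$\int_{\mathbb Q_p^\times}k_{u\alpha,\Phi_p(\cdot,u)}\,d^\times u .$$
The integrand is locally constant in $u$. So these local factors span the same space as the $k_{\beta,\varphi}$ with $\beta\in\alpha\mathbb Q_p^\times$. This is exactly the part of $\mathcal K_p$ supported on $\alpha\mathbb Q_p^\times NL_p^\times$. Moreover, $\mathcal K_p$ is the direct sum of its parts supported on the cosets of $\mathbb Q_p^\times NL_p^\times$. The same statements hold for $L'$.

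Outside a finite set $S$, the local factor of $W_\Phi$ is the spherical vector, which is supported on $NL_p'^\times$. It follows that, for any $\alpha'\in K^\times$, the restriction of $W_\Phi$ to the coset $\alpha'\hat{\mathbb Q}^\times N\hat L'^\times$, extended by zero, equals $W_{\Phi'}$ for some $\Phi'$ attached to $(L',\xi',\alpha')$.

This restriction vanishes unless the coset is trivial outside $S$, and only finitely many cosets have that property. Let the $\alpha_j$ represent those which meet $K^\times$. This proves the claim for $e=1$. The operator (8) commutes with restriction to these cosets, so the claim follows for all $e$. ∎

**The $t_p$ are Hecke operators.** For almost all split $p$, we have $V_p=M_2(\mathbb Q_p)$, and $\Phi_p$ is the characteristic function of $M_2(\mathbb Z_p)\times\mathbb Z_p^\times$. The two $\mathrm{GL}_2$ factors in (2) give Hecke operators $T_{\mathfrak p}$ and $T_{\mathfrak p^\sigma}$.

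The number of index $p$ sublattices of $\mathbb Z_p^2$ containing the columns of an integral matrix $x$ is
$$1_{p\mid\det x}+p\cdot1_{x\in pM_2(\mathbb Z_p)}.$$
The same count holds for rows. Hence $T_{\mathfrak p}\Phi=T_{\mathfrak p^\sigma}\Phi=t_p\Phi$. Since $t_p$ commutes with $G$, a polynomial $e$ in such operators $T_{\mathfrak p}$ acts on $\Phi$ through the substitution $T_{\mathfrak p}\mapsto t_p$. By equivariance,
$$h(e\Phi)=e\,h(\Phi).\tag{9}$$
In the product case, we let all the operators act as $T_p$ on the first factor.

## 5. The Shimura curve side

We use three known results. In each, $\psi$ is a character of a quadratic étale algebra, and its restriction to the base field is inverse to the central character.

* **Tunnell–Saito** [Tu, Sa, Wa]. Let $\pi_0$ be a tempered representation of $\mathrm{GL}_2$ over a $p$-adic field. For exactly one quaternion algebra containing the quadratic algebra, the transfer of $\pi_0$ has a nonzero $\psi^{-1}$-equivariant functional. Its invariant is $\varepsilon(\pi_0\otimes\operatorname{Ind}\psi)\det(\operatorname{Ind}\psi)(-1)$. The functional is unique up to scalars.
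* **Waldspurger** [Wa]. Let $g$ be a weight 2 newform, and let $\psi$ be a character of $F_2$ trivial at infinity. The $\psi$-weighted geodesic has nonzero $g$-component on some Shimura curve for $B_0$ if and only if $B_0$ has the above local invariants and $L(g\otimes\operatorname{Ind}\psi,1)\neq0$. If this value is nonzero, an indefinite $B_0$ with these invariants exists. For split $F_2$, this is Hecke's integral formula.
* **Gross–Zagier, in the form of Yuan–Zhang–Zhang** [YZZ, Ch. 1]. Let $\psi$ be a finite order character of $K_1$. The $\psi$-weighted CM divisor has nontorsion $g$-component in the Jacobian of some Shimura curve for $B_0$ if and only if $B_0$ has the above invariants at all finite primes and $L'(g\otimes\operatorname{Ind}\psi,1)\ne0$.

For a finite prime $\mathfrak q$ of $F$, we have
$$\varepsilon(\pi_{\mathfrak q}\otimes\chi_1)\chi_{1,\mathfrak q}(-1)=\varepsilon(\pi_{\mathfrak q}\otimes\chi_2)\chi_{2,\mathfrak q}(-1).\tag{10}$$
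Indeed, both sides are 1 if $\mathfrak q\nmid\mathfrak n$. Otherwise $\chi_{1,\mathfrak q}=\chi_{2,\mathfrak q}$ by (H). Taking the product over $\mathfrak q$ gives $w(E,\chi_1)=-w(E,\chi_2)=-1$. Therefore
$$L'(E/M,\chi,1)=L'(E,\chi_1,1)\,L(E,\chi_2,1).\tag{11}$$

Consider $Y,D,\gamma,b$ attached to $(L',\xi')$ and some $B_0$. Let $J$ be the Jacobian of $\overline Y$. Let $\mathbf e$ be the rational Hecke projector onto the part where $T_p=a_p(f)\in\mathbb Z$ for almost all $p$ split in $F$.

By Chebotarev's theorem, this is the part belonging to $f$ and $f\otimes\chi_F$. This pair is stable under duality. So $\mathbf e$ is self-adjoint, and it commutes with all Hecke correspondences. By Eichler–Shimura and Faltings, $\mathbf eJ$ is $F$-isogenous to a power $E^d$.

Put $\mathcal E=(E(F_1)\otimes\mathbb Q)^{\chi_1}$. Let $\operatorname{pr}^-:E(\mathbb C)\otimes\mathbb Q\to\mathbb R/\mathbb Q$ be the coefficient of $\lambda^-$.

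**Proposition 6.** *Put $I(\Phi')=\int_{b\times\gamma}(\mathbf e\otimes1)h(\Phi')\in\mathbb T$.*

**(a)** *We have $I(\Phi')\in\operatorname{pr}^-(\mathcal E)\otimes\overline{\mathbb Q}$.*

**(b)** *Some $B_0$ and $\Phi'$ give $I(\Phi')\ne0$ if and only if $L'(E/M,\chi,1)\ne0$.*

*Proof.* The divisor $Z=Z_1(\Phi')$ is the Hecke correspondence of the function $x\mapsto\Phi'(x,Q(x)^{-1})$ on $\hat B_0^\times$. Every locally constant, compactly supported function on $\hat B_0^\times$ arises in this way.

Integration of harmonic 1-forms along $\gamma$ defines a class in $H_1(\overline Y,\overline{\mathbb Q})$. When $\gamma$ joins cusps, this is the Manin–Drinfeld theorem. Integration along $b$ gives the class $[D]$ under the Abel–Jacobi isomorphism
$$J(\mathbb C)\otimes\overline{\mathbb Q}=(\mathbb R/\mathbb Q)\otimes_{\mathbb Q}H_1(\overline Y,\overline{\mathbb Q}).$$
By Proposition 1,
$$I(\Phi')=\pm\langle\mathbf e[D],\,Z_*\mathbf e\gamma\rangle,\tag{12}$$
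where the bracket is the intersection pairing.

(a) By the theory of complex multiplication, $D$ is algebraic and is an eigenvector for $\operatorname{Gal}(\overline{\mathbb Q}/K_1)$. Its character is $\psi_1$, up to inversion and conjugation. By (7), the Galois module generated by $\mathbf e[D]$ is therefore zero or the irreducible self-dual representation $\operatorname{Ind}_F^{\mathbb Q}\chi_1$. We can write
$$\mathbf e[D]=D^-+D^+,$$
where $\operatorname{Gal}(\overline{\mathbb Q}/F)$ acts on $D^-$ by $\chi_1$ and on $D^+$ by $\chi_1^\sigma$. Complex conjugation acts on $D^\pm$ by $\pm1$.

On the canonical model of $Y$, complex conjugation is $[z,g]\mapsto[\bar z,g]$ [Sh]. It fixes $\gamma$, commutes with $Z$ and $\mathbf e$, and changes the sign of the intersection pairing. So $D^+$ contributes zero to (12).

An $F$-isogeny $\mathbf eJ\to E^d$ takes $D^-$ into $\mathcal E^d\otimes\overline{\mathbb Q}$. Under this isogeny, pairing with $Z_*\mathbf e\gamma$ becomes a $\overline{\mathbb Q}$-linear combination of the $d$ coordinates $\operatorname{pr}^-$. This proves (a).

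(b) For $g\in\{f,f\otimes\chi_F\}$, (7) gives $L(g\otimes\operatorname{Ind}\psi_i^{\pm1},s)=L(E,\chi_i,s)$. If $I(\Phi')\neq0$, then $\mathbf e[D]$ and $\mathbf e\gamma$ are nonzero. By Gross–Zagier and Waldspurger, both factors in (11) are nonzero.

Conversely, suppose both factors are nonzero. By inductivity of root numbers, the invariant at $p$ prescribed for $(g,\psi_i^{\pm1})$ is
$$\prod_{\mathfrak q\mid p}\varepsilon(\pi_{\mathfrak q}\otimes\chi_i)\chi_{i,\mathfrak q}(-1).$$
Here the square of the Langlands constant is $\chi_{F,p}(-1)$, and it cancels the same factor in the determinant. By (10), this invariant is independent of $i$ and $g$.

So there is a single indefinite $B_0$, containing $K_1$ and $F_2$, that satisfies all the local conditions. At a sufficiently small level, $\mathbf e[D]\ne0$, and $\gamma$ has nonzero components for both $f$ and $f\otimes\chi_F$.

Then $D^-\neq0$. Otherwise the line through $\mathbf e[D]$ would be stable under the Galois groups of both $K_1$ and $F$, contrary to irreducibility.

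The conjugation-invariant part of $\mathbf eH_1(\overline Y,\overline{\mathbb Q})$ is the sum of two nonisomorphic irreducible Hecke modules. So $\mathbf e\gamma$ generates it. It pairs perfectly with the anti-invariant part. Hence some $Z$ makes (12) nonzero. ∎

## 6. Proof of the Theorem

By (H) and Tunnell–Saito, the $\chi$-coinvariants of $\pi_{\mathbb Q}$ under $T_M(\hat F)$ form a $\mathbb Q$-line. Both maps $\phi\mapsto\mathrm{AJ}(h_\phi^\pm)$ factor through this line.

### Step 1. The real coordinate vanishes

Choose $\jmath\in\mathrm{GL}_2(F)$ inducing the nontrivial automorphism of $M/F$ by conjugation. At $\infty_1$ it exchanges the two fixed points of $M^\times$. At $\infty_2$ it reverses the orientation of the geodesics. So $\jmath\widetilde C=-\iota_1\widetilde C$.

Since $\chi$ is invariant under this automorphism, right translation by $\jmath$ takes $C_\chi$ to $-\iota_1C_\chi$. Thus
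$$\mathrm{AJ}(h^+_{\jmath\phi})=-\mathrm{AJ}(h_\phi^+).\tag{13}$$

On the torus-invariant functional of $\pi_{\mathfrak q}\otimes\chi_2$, the element $\jmath$ acts by $\varepsilon(\pi_{\mathfrak q}\otimes\chi_2)$. This is a case of a theorem of Prasad [Pr], and it is easy to check here. If $\mathfrak q$ splits in $M$, it is the local functional equation. Otherwise the representation is a principal series $\operatorname{Ind}(\vartheta,\vartheta^{-1})$, and the functional is integration over the compact torus. Modulo the torus we may take $\jmath=\operatorname{diag}(1,-1)$. It acts by $\vartheta(-1)$, which is the root number.

Since $\chi_2$ is totally even and both archimedean root numbers are $-1$, the element $\jmath$ acts on the line of coinvariants by
$$\prod_{\mathfrak q}\varepsilon(\pi_{\mathfrak q}\otimes\chi_2)\,\chi_{2,\mathfrak q}(\det\jmath)=w(E,\chi_2)=1 .$$
Together with (13), this gives $\mathrm{AJ}(h^+_\phi)=0$.

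### Step 2. Passing between $X$ and $X_F$

Let $X$ be attached to $(L,\xi,\alpha)$ for some $\alpha$. The character $(g,c)\mapsto\omega_0(c)$ of $G(\mathbb A)$ defines a locally constant function $s:X\to\{\pm1\}$.

The functional $\mathrm{AJ}$ on $X$ factors through the part of cohomology on which the centre of $G$ acts by $\omega_0$. Multiplication by $s$ identifies this part with the cuspidal cohomology of $B^\times/F^\times$, and it commutes with the $T_{\mathfrak p}$.

Suppose a constituent of this part has eigenvalues $a_{\mathfrak p}(E)$ for almost all $\mathfrak p$ of degree one. These primes have density one. By Chebotarev's theorem, applied to the Galois representations of Hilbert modular forms, its Jacquet–Langlands transfer is $\pi$.

Then $B$ can ramify only at primes dividing $\mathfrak n$. These primes split in $M\subset B$, so $B=M_2(F)$.

In that case, $sC$ maps to a nonzero rational multiple of $C_\chi$ or $\iota_1C_\chi$, depending on the choice of coordinates. Write $\Pi$ for $s$ times the pullback of the $\pi$-part of $H^2_{\rm cusp}(X_F,\mathbb Q)$. On $\Pi$, the functional $\mathrm{AJ}$ kills the $\iota_2$-odd classes. It takes $s\,h_\phi^\pm$ to a nonzero rational multiple of $\mathrm{AJ}(h_\phi^\pm)$.

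### Step 3. Special divisors give every $h^-_\phi$

Take $V=\{x\in M_2(F):x^\sigma=x^{\rm adj}\}$, with $Q=\det$ and
$$(g,c)x=c\,gx(g^\sigma)^{\rm adj}.$$
The embedding of $M$ makes $V$ a free $L$-module of rank one, and the adjoint involution of $L$ fixes $K$. So $V$ is one of the spaces of §2, with $B=M_2(F)$.

The stabilizer of $(x,u)=(1,1)$ is $\mathrm{PGL}_2/\mathbb Q$, embedded by $g\mapsto(g,\det g^{-1})$. The divisors $Z_1(\Phi)$ include, up to scalars, all Hecke translates of the corresponding modular curve. Their pairings with $\Pi$ are the periods
$$\int_{\mathrm{PGL}_2(\mathbb Q)\backslash\mathrm{PGL}_2(\mathbb A)}\phi(g)\,\omega_0(\det g)\,dg,$$
for automorphic forms $\phi\in\pi$ of weight $\pm(2,-2)$.

This period functional is nonzero on $\pi$ exactly when the twisted Asai $L$-function has a pole at the edge of the critical strip [HLR, Fl]. In the unitary normalization, and up to finitely many Euler factors,
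$$L(z,\operatorname{As}\pi\otimes\omega_0)=\zeta(z)\,L(z,\operatorname{Ad}f\otimes\chi_F).$$
The last factor does not vanish at $z=1$, so there is a pole. At infinity the functional is the duality pairing of the two discrete series, which is nonzero in weight $(2,-2)$. Hence the $\Pi$-component $h(\Phi)_\Pi$ is nonzero for some rational $\Phi$.

The form $h(\Phi)_\Pi$ has type $(1,1)$ and is odd under $\iota_1\iota_2$. Its image under $\iota_2$ has type $(2,0)+(0,2)$. So the equivariant map
$$\Phi\longmapsto(1+\iota_2^*)\,h(\Phi)_\Pi$$
is nonzero, and its image has eigenvalues $(-1,+1)$. By irreducibility, it maps the rational $\Phi$ onto $\{s\,h_\phi^-:\phi\in\pi_{\mathbb Q}\}$.

Using Step 2, for each $\phi$ we can therefore find a rational $\Phi$ with
$$\mathrm{AJ}(h^-_\phi)=\mathrm{AJ}(h(\Phi)_\Pi).\tag{14}$$

### Step 4. Algebraicity

Apply Lemma 5 to this $\Phi$. We obtain finitely many $\Phi_j'$ on products $Y_j\times Y_j$.

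Fix levels for $X$ and the $Y_j$. Only finitely many systems of Hecke eigenvalues occur in their cuspidal cohomology. Choose a rational polynomial $e$, in the $T_{\mathfrak p}$ at good split primes, that equals 1 on the system $(a_{\mathfrak p}(E))$ and 0 on all the other systems. This is possible because the $a_{\mathfrak p}(E)$ are rational. On each $Y_j$ it acts as $\mathbf e$.

Now combine (14), Step 2, (9), Lemma 5 and Proposition 3:
$$\mathrm{AJ}(h_\phi^-)=\mathrm{AJ}(h(e\Phi))=\sum_jI(\Phi'_j)\quad\text{in }\mathbb T.\tag{15}$$

By Proposition 6(a), the right side lies in $\operatorname{pr}^-(\mathcal E)\otimes\overline{\mathbb Q}$. Apply a $\mathbb Q$-linear map $\overline{\mathbb Q}\to\mathbb Q$ fixing 1. This gives $P\in\mathcal E$ with $\mathrm{AJ}(h_\phi^-)=\operatorname{pr}^-(P)$.

Complex conjugation acts on $\mathcal E$ by $-1$, so $P=\operatorname{pr}^-(P)\lambda^-$. By Step 1, $P_\chi(\phi)=P$. This proves (a).

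### Step 5. Nonvanishing

If $P_\chi(\phi)\ne0$, then some term in (15) is nonzero. Proposition 6(b) gives $L'(E/M,\chi,1)\neq0$.

Conversely, suppose this derivative is nonzero. By Proposition 6(b), choose $\Phi'$ with $I(\Phi')\ne0$. Apply Lemma 5 in the other direction to obtain $(\alpha_j,\Phi_j)$ for $(L,\xi)$. Choose $e$ as in Step 4 for all the surfaces and curves involved. Proposition 3 gives
$$0\ne I(\Phi')=\sum_j\mathrm{AJ}(e\,h(\Phi_j)).$$
Choose a nonzero term. By Step 2, its quaternion algebra is split, and $\mathrm{AJ}(h_\phi^\pm)\neq0$ for some $\phi$ and some sign. Hence $P_\chi(\phi)\ne0$.

Finally, suppose $\mathfrak c$ is prime to $\mathfrak n$. The test vector theorem of Gross–Prasad [GP] says that the newvector attached to the order of conductor $\mathfrak c$ has nonzero image in the line of coinvariants. So we may take this vector for $\phi$. This proves (b). ∎

### Proof of the Corollary

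If $\mathfrak n=1$, then (H) is empty, and
$$w(E,\chi_2)=\prod_{\mathfrak q}\chi_{2,\mathfrak q}(-1)=1$$
for every genus character. Part 1 is the Theorem with $\chi=1$.

In part 2, every character of $\operatorname{Pic}\mathcal O$ is a genus character. By the Theorem, each sum $\sum_{\mathfrak a}\chi(\mathfrak a)P_{\mathfrak a}$ lies in the $\chi$-eigenspace of $E(H_{\mathcal O})\otimes\mathbb Q$. Fourier inversion on $\operatorname{Pic}\mathcal O$ gives both assertions. ∎
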